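\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Small scale deviations]{Deviations from quantum ergodicity at small scales}
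\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed negatively curved manifold of dimension $d$, we bound the number of Laplace eigenfunctions that give the wrong mass to some small ball. The exponent in the bound is essentially the number of visits that a geodesic pays to the ball before the Ehrenfest time. Almost all eigenfunctions therefore equidistribute at the scale $(\log\lambda)^{-\alpha}$ for every $\alpha<1/(d-1)$. The range known before was $\alpha<1/(2d)$, and the new one is optimal for logarithmic quasimodes. On a compact congruence locally symmetric space, of any dimension and rank, we average over Hecke correspondences instead and get past logarithms. Quantum ergodicity then holds at a polynomial rate, and almost all Hecke--Maass forms equidistribute at a polynomial scale and satisfy a subconvex bound for the sup norm.
\end{abstract}

\maketitle

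\section{Results and questions about the mass of eigenfunctions in small balls}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\geq 2$. Its volume $dx$, and the Liouville measure $L$ on $S^*M$, are normalized to have total mass one. Put $P=\sqrt{-\Delta}$, and let $(\phi_j)$ be an orthonormal basis of $L^2(M)$ with $P\phi_j=\lambda_j\phi_j$. The number of $\lambda_j$ in $[\lambda,2\lambda]$ is of order $\lambda^d$.

A unit vector $\phi\in L^2(M)$ defines a probability measure $\mu_\phi=|\phi|^2dx$. We compare it with the volume at the scale $r$ by means of
$$D(\phi,r)=\sup_{x\in M}\left|\frac{\mu_\phi(B(x,r))}{\vol B(x,r)}-1\right|.$$
The problem of small scale quantum ergodicity is to decide how fast $r$ may shrink with $\lambda_j$ while $D(\phi_j,r)$ stays small for almost all $j$.

\subsection{Background}
Suppose that $M$ is negatively curved. For fixed $r$, the quantum ergodicity theorem \cite{Shn,Zel87,CdV} gives $D(\phi_j,r)\to0$ along a subsequence of density one. A rate was found by Zelditch, and extended to other systems by Schubert \cite{Sch}. See \cite{Non} for a recent survey.

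\begin{thm}\cite{Zel94} Let $A$ be a classical pseudodifferential operator of order $0$, with principal symbol $\sigma_A$. Then
\begin{equation}\label{e:zel}
\sum_{\lambda_j\leq\lambda}\Big|\la A\phi_j,\phi_j\ra-\int\sigma_A\,dL\Big|^2=O\Big(\frac{\lambda^d}{\log\lambda}\Big).
\end{equation}
\end{thm}

Han \cite{Han} and Hezari--Rivi\`ere \cite{HR} applied such moment estimates to shrinking observables. They showed that almost all eigenfunctions give balls of radius $(\log\lambda)^{-\alpha}$ a mass comparable to their volume. The best range in these papers is $\alpha<1/(2d)$.

Polynomial rates and scales are known for Hecke eigenfunctions on certain quotients of the hyperbolic plane. Luo and Sarnak \cite{LS} treated the modular surface, and the asymptotics of the variance were later found in \cite{SZ} and, for quaternion algebras, in \cite{Nel}. These works use formulas specific to $GL_2$. Lindenstrauss's theorem \cite{Lin} and its extension \cite{SV} apply to every Hecke eigenfunction, but they give no rate. I know of no polynomial rate for a group that is not a form of $SL_2$.

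Our method comes from Anantharaman's study of the damped wave equation \cite{An}, which refines an argument of Sj\"ostrand \cite{Sj}. There the damping is replaced by its average over a time of order $\log\lambda$. The eigenvalues with an atypical decay rate are then counted by the trace of a positive operator, which quantizes the set where this average is atypical. Finally, a large deviation estimate bounds the volume of that set. Anantharaman and Rivi\`ere \cite{AR} carried this scheme over to the matrix elements of a fixed observable. We apply it to observables that shrink with $\lambda$, and then to a second kind of averaging.

\subsection{Logarithmic quasimodes}
An argument that follows the wave group for a time $\log\lambda$ does not distinguish frequencies at distance $1/\log\lambda$. The following class is therefore natural. Given $W\geq0$, a \emph{$W$-family at height $\lambda$} is an orthonormal family $(\psi_j)$ in $L^2(M)$ such that
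$$\|(P-s_j)\psi_j\|\leq\frac{W}{\log\lambda}\qquad\text{for some }s_j\in[\lambda,2\lambda].$$
The eigenfunctions with $\lambda_j\in[\lambda,2\lambda]$ form a $0$-family.

\subsection{Three questions, and the results}
We address the following questions.

\smallskip
{\bf (Q1) (Logarithmic scales)} For which $\alpha$ do almost all eigenfunctions equidistribute at the scale $(\log\lambda)^{-\alpha}$?

\smallskip
{\bf (Q2) (Optimality)} At which scale does equidistribution fail for $W$-families?

\smallskip
{\bf (Q3) (Beyond logarithms)} Can the gain $1/\log\lambda$ in \eqref{e:zel}, and the scale $(\log\lambda)^{-\alpha}$, be replaced by negative powers of $\lambda$?

\smallskip
The first theorem is a large deviation bound that is uniform in the radius.

\begin{thm}\label{t:main} Let $M$ have negative sectional curvature, and fix $\eps>0$ and $W\geq0$. There are $c,C,r_0>0$ such that, for every $W$-family $(\psi_j)$ at height $\lambda\geq 3$ and every $r$ with $(\log\lambda)^{-1}\leq r\leq r_0$,
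$$\sharp\{j:\ D(\psi_j,r)>\eps\}\leq C\lambda^d\,r^{-3d}\exp\Big(-c\,\frac{r^{d-1}\log\lambda}{|\log r|}\Big).$$
\end{thm}

Since $|\log r|\leq\log\log\lambda$ in this range, we obtain:

\begin{coro}\label{c:log} Let $M$ have negative sectional curvature, and let $r=r(\lambda)\to0$ satisfy
$$\frac{r^{d-1}\log\lambda}{(\log\log\lambda)^2}\longrightarrow+\infty.$$
Then, for each $\eps>0$, the proportion of the $\lambda_j\in[\lambda,2\lambda]$ with $D(\phi_j,r)>\eps$ tends to $0$. If $r=(\log\lambda)^{-\alpha}$ with $0<\alpha<1/(d-1)$, this proportion is $O((\log\lambda)^{-N})$ for every $N$.
\end{coro}

\begin{rem} On a surface, the limiting exponent goes from $1/4$ to $1$. The quantity $r^{d-1}\log\lambda$ is the expected number of visits to a ball of radius $r$ by a geodesic of length $\log\lambda$. The new input is Proposition \ref{p:LD}. In it, the growing derivatives of the observable cost only a factor $|\log r|$.
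\end{rem}

The exponent $1/(d-1)$ is the exact threshold for $W$-families with $W>0$.

\begin{thm}\label{t:sharp} Let $M$ be any closed manifold. Fix $x\in M$ and $W>0$, and let $r=r(\lambda)\geq\lambda^{-1/2}$ satisfy $r^{d-1}\log\lambda\to0$. Then the span of the $\phi_j$ with $\lambda\leq\lambda_j<2\lambda$ has an orthonormal basis $(\psi_j)$ which is a $W$-family, and for which
$$\mu_{\psi_j}(B(x,r))=o\big(\vol B(x,r)\big)$$
holds uniformly, outside a set of $o(\lambda^d)$ indices.
\end{thm}

\begin{rem} Theorem \ref{t:sharp} concerns quasimodes. True eigenfunctions are expected to equidistribute at much smaller scales. The theorem shows that a proof of this must separate eigenvalues at distance $o(1/\log\lambda)$, or use some further structure. I do not know how to do so on a general manifold, where (Q3) remains open.
\end{rem}

Hecke operators provide such a structure. Let $\bG$ be a connected, simply connected, absolutely almost simple group over a number field $\IF$. Assume that $\bG$ is anisotropic over $\IF$ and that $G_\infty=\bG(\IF\otimes\IR)$ is not compact. Let $X=G_\infty/K_\infty$ be its symmetric space, of dimension $d$ and rank $\rk X$. Let $K_f$ be a compact open subgroup of $\bG(\IA_f)$, and put $\Gamma=\bG(\IF)\cap K_f$. When the image of $\Gamma$ in the isometry group acts freely on $X$, we call $M=\Gamma\backslash X$ a \emph{compact congruence manifold}. There are real hyperbolic examples in every dimension.

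A \emph{Hecke--Maass basis} is an orthonormal basis of $L^2(M)$ made of joint eigenfunctions of the invariant differential operators and of the spherical Hecke algebras at all places outside a fixed finite set. For these bases the answer to (Q3) is positive.

\begin{thm}\label{t:arith} Let $M$ be a compact congruence manifold and $(\phi_j)$ a Hecke--Maass basis. There are $\delta,C>0$ such that the following holds for $\lambda\geq1$.

(i) For every $a\in L^\infty(M)$,
$$\sum_{\lambda_j\leq\lambda}\Big|\int a\,|\phi_j|^2dx-\int a\,dx\Big|^2\leq C\lambda^{d-\delta}\|a\|_\infty^2.$$

(ii) If $\rk X=1$, then for every classical pseudodifferential operator $A$ of order $0$,
$$\sum_{\lambda_j\leq\lambda}\Big|\la A\phi_j,\phi_j\ra-\int\sigma_A\,dL\Big|^2=O_A(\lambda^{d-\delta}).$$
\end{thm}

\begin{coro}\label{c:arith} In the same setting, there is $\delta'>0$ such that all but $O(\lambda^{d-\delta'})$ of the indices $j$ with $\lambda_j\leq\lambda$ satisfy
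$$D(\phi_j,\lambda^{-\delta'})=O(\lambda^{-\delta'})\qquad\text{and}\qquad
\|\phi_j\|_\infty=O\big(\lambda^{(1-\delta')(d-\rk X)/2}\big).$$
\end{coro}

\begin{rem} The local bound for the sup norm is $\lambda^{(d-\rk X)/2}$. A power saving for \emph{every} form goes back to Iwaniec and Sarnak \cite{IS} for surfaces. Marshall \cite{Mar} proved one for most quasi-split groups, a class that does not contain the isometry groups of real hyperbolic spaces of large dimension. Corollary \ref{c:arith} allows a sparse set of exceptions, but it holds for all groups. I have not optimized $\delta$. In the $GL_2$ cases quoted above, the known variance estimates for a fixed smooth observable are much sharper.
\end{rem}

\begin{rem} Before the Ehrenfest time, a geodesic supplies only about $\log\lambda$ independent samples of an observable. The Hecke correspondences at the primes below $\lambda^c$ supply a power of $\lambda$. Brooks, Le Masson and Lindenstrauss \cite{BLL} had the idea of proving quantum ergodicity with an averaging operator in place of the flow. They use one operator, and obtain a logarithmic rate. To use many primes we need a lower bound for Hecke eigenvalues, and we take it from the amplification method \cite{IS,SV}.
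\end{rem}

\section{Visits of a geodesic to a small ball}\label{s:visits}

In Sections \ref{s:visits} to \ref{s:count}, $M$ is negatively curved and $G^t$ is the geodesic flow on $S^*M$. Functions on $M$ are also viewed as functions on $S^*M$. We write
$$\bar a=\int a\,dL,\qquad \la a\ra_T=\frac1T\int_0^Ta\circ G^t\,dt.$$

\subsection{Symbolic model}
We use the following description of the flow \cite{Bow73,BR}. There are a topologically mixing two-sided subshift of finite type $(\Sigma,\sigma)$, a H\"older function $\ell>0$ on $\Sigma$, and a H\"older map $\pi:\Sigma\to S^*M$, with $\pi(\sigma\omega)=G^{\ell(\omega)}\pi(\omega)$. There is also a Gibbs measure $\nu$ on $\Sigma$, for a H\"older potential, such that
\begin{equation}\label{e:susp}
\int f\,dL=\frac1{\bar\ell}\int_\Sigma\int_0^{\ell(\omega)}f(G^s\pi\omega)\,ds\,d\nu(\omega),\qquad\bar\ell=\int\ell\,d\nu.
\end{equation}
(If the coding is only transitive, we pass to a power of $\sigma$ on one cyclic component.) By \cite[Chapter 1]{Bow75}, there are $C$ and $\gamma<1$ such that
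\begin{equation}\label{e:psi}
|\nu(E\cap E')-\nu(E)\nu(E')|\leq C\gamma^n\,\nu(E)\nu(E')
\end{equation}
whenever $E$ depends on the coordinates $\leq i$ and $E'$ on the coordinates $\geq i+n$. We increase $\gamma$ so that $\pi$ and $\ell$ vary by $O(\gamma^n)$ on each cylinder based on $[-n,n]$.

\begin{lem}\label{l:bern} Fix $\eps\in(0,1)$ and $A\geq1$. Let $0<r\leq\frac12$. Let $F:\Sigma\to[0,A]$ have mean $\bar F\geq r^d/A$, and suppose that for each $n$ it varies by at most $Ar^{-2}\gamma^n$ on each cylinder based on $[-n,n]$. Then, for all $N\geq1$,
$$\nu\Big\{\Big|\sum_{i=0}^{N-1}F\circ\sigma^i-N\bar F\Big|>\eps N\bar F\Big\}\leq2\exp\Big(-c\,\frac{N\bar F}{|\log r|}\Big),$$
where $c>0$ does not depend on $r$, $F$ or $N$.
\end{lem}

\begin{proof}
Put $\eta=\eps/5$ and $n=\lceil C_1|\log r|\rceil$. Let $F_n$ be the conditional expectation of $F$ given the coordinates in $[-n,n]$. It has mean $\bar F$ and takes values in $[0,A]$. If $C_1=C_1(\eps,A)$ is large, then $\|F-F_n\|_\infty\leq\eta\bar F$, and the factor $C\gamma^n$ in \eqref{e:psi} is at most $\eta$.

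Split $S=\sum_{i<N}F_n\circ\sigma^i$ into $m=3n$ sums $S_1,\dots,S_m$, according to the class of $i$ modulo $m$. Let $N_s$ be the number of terms of $S_s$. Consecutive terms of $S_s$ depend on blocks of coordinates at distance $n$. By \eqref{e:psi}, the conditional expectation of each term, given the earlier ones, lies between $(1-\eta)\bar F$ and $(1+\eta)\bar F$.

Put $\theta=\eta/A$. For $0\leq y\leq A$ we have $e^{\pm\theta y}\leq1\pm(1\pm\eta)\theta y$. Integrating the terms one at a time, starting from the last, gives
$$\int e^{\pm\theta S_s}d\nu\leq\exp\big(\pm(1\pm\eta)^2\theta N_s\bar F\big).$$
Since $\sum N_s=N$, H\"older's inequality yields
$$\int e^{\pm\theta S/m}d\nu\leq\exp\big(\pm(1\pm\eta)^2\theta N\bar F/m\big).$$
By Markov's inequality, $|S-N\bar F|\leq4\eta N\bar F$ outside a set of measure $2\exp(-\eta\theta N\bar F/m)$. Replacing $F_n$ by $F$ changes $S$ by at most $\eta N\bar F$.
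\end{proof}

\subsection{Large deviations for a shrinking target}
Let $k\geq1$ be the integer of Proposition \ref{p:husimi}. An \emph{$A$-bump of radius $r$} is a smooth function $a:M\to[0,1/r]$, supported in a ball of radius $2r$, such that
$$\bar a\geq r^{d-1}/A,\qquad\|a\|_{C^l}\leq Ar^{-l-1}\quad(1\leq l\leq k).$$
With this normalization, one visit to the ball contributes $O(1)$ to $\int a\circ G^t\,dt$.

\begin{prop}\label{p:LD} Let $a$ be an $A$-bump of radius $r\leq\frac12$, and let $T\geq1$. Then $0\leq\la a\ra_T\leq C_M$, where $C_M$ depends only on $M$. For $\eps\in(0,1)$,
$$L\big\{|\la a\ra_T-\bar a|>\eps\bar a\big\}\leq C\exp\Big(-c\,\frac{Tr^{d-1}}{|\log r|}\Big),$$
where $c,C>0$ depend only on $M$, $A$ and $\eps$.
\end{prop}

\begin{proof}
A geodesic segment shorter than the injectivity radius is minimizing. It thus spends a time at most $4r$ in a ball of radius $2r$, and the integral of $a$ along it is at most $4$. This proves the first claim. It also shows that
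$$F(\omega)=\int_0^{\ell(\omega)}a(G^s\pi\omega)\,ds$$
is bounded independently of $r$. By \eqref{e:susp}, $\bar F=\bar\ell\,\bar a$. The bounds on $a$ and $\nabla a$ show that $F$ satisfies the hypotheses of Lemma \ref{l:bern}, with a larger $A$. So does $\ell$, with $r=\frac12$.

We may assume that $T$ is large in terms of $\eps$. Put $\eta=\eps/5$, and
$$N_-=\lfloor(1-2\eta)T/\bar\ell\rfloor,\qquad N_+=\lceil(1+2\eta)T/\bar\ell\rceil.$$
Consider the Birkhoff sums of $F$ and of $\ell$ over $1\leq i\leq N_-$ and over $0\leq i<N_+$. By the lemma, all four are within a factor $1\pm\eta$ of their means, outside a set of $\omega$ of measure $C\exp(-cTr^{d-1}/|\log r|)$.

For the remaining $\omega$, the first sum of $\ell$ is at most $T-\max\ell$, and the second is at least $T+\max\ell$. Since $a\geq0$, for $0\leq s<\ell(\omega)$ we get
$$\sum_{1\leq i\leq N_-}F(\sigma^i\omega)\leq T\la a\ra_T(G^s\pi\omega)\leq\sum_{0\leq i<N_+}F(\sigma^i\omega).$$
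Both outer terms are within $\eps T\bar a$ of $T\bar a$. Formula \eqref{e:susp} converts the bound for $\nu$ into a bound for $L$.
\end{proof}

\section{Averaging along the flow}\label{s:ave}

Put $h=1/\lambda$. In Section \ref{s:quant} we attach to each unit vector $\psi$ a positive measure $m_\psi$ on $S^*M$, which lifts $\mu_\psi$ up to a small error. The next proposition says that $\psi$ gives the right mass to a bump, unless $m_\psi$ charges the set of atypical trajectories.

\begin{prop}\label{p:ave} Fix $\eps\in(0,1)$, $W$ and $A$. There are $\kappa,r_0>0$ with the following property. Let $a$ be an $A$-bump of radius $r$, with $(\log\lambda)^{-1}\leq r\leq r_0$. Put
$$T=\kappa\log\lambda,\qquad Z=\big\{|\la a\ra_T-\bar a|>\eps\bar a\big\}\subset S^*M.$$
If $\psi$ belongs to a $W$-family at height $\lambda$ and $m_\psi(Z)\leq\eps\bar a^2$, then
$$|\mu_\psi(a)-\bar a|\leq C_0\,\eps\bar a,$$
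where $C_0$ depends only on $M$.
\end{prop}

\begin{proof}
Taking $r_0$ small forces $\lambda$ to be large, and also gives $\bar a\leq1$. As in \cite{Sj,An}, we write $\la a\ra_T-a$ as a derivative along the flow. The function
$$g_T=\int_0^T\Big(1-\frac tT\Big)\,a\circ G^t\,dt$$
satisfies
$$\dot g_T=\la a\ra_T-a,\qquad0\leq g_T\leq T\la a\ra_T,$$
where $\dot g$ denotes the derivative of $g\circ G^t$ at $t=0$. There is $\Lambda$, depending only on $M$, such that $\|g_T\|_{C^k}\leq Ce^{\Lambda T}\|a\|_{C^k}$.

Choose $\kappa$ with $\kappa\Lambda\leq\frac18$ and $\kappa W\leq\eps$. Both $\|a\|_{C^k}$ and $1/\bar a$ are bounded by powers of $\log\lambda$. Hence the remainders in Proposition \ref{p:husimi}, for the functions $1$, $a$ and $g_T$, are $O(h^{1/4})$, which is much smaller than $\eps\bar a$. In particular the total mass of $m_\psi$ is $1+O(h^{1/4})$, and
\begin{equation}\label{e:inv}
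|\mu_\psi(a)-m_\psi(\la a\ra_T)|\leq\frac{2W}{\log\lambda}\,T\,m_\psi(\la a\ra_T^2)^{1/2}+O(h^{1/4}).
\end{equation}
Outside $Z$ we have $|\la a\ra_T-\bar a|\leq\eps\bar a$, and on $Z$ we have $\la a\ra_T\leq C_M$. The hypothesis on $m_\psi(Z)$ then gives
$$|m_\psi(\la a\ra_T)-\bar a|\leq C\eps\bar a,\qquad m_\psi(\la a\ra_T^2)\leq C\bar a^2,$$
with $C$ depending only on $M$. Since $WT/\log\lambda\leq\eps$, the claim follows from \eqref{e:inv}.
\end{proof}

\section{Counting the atypical states by a trace}\label{s:count}

We now prove Theorem \ref{t:main}. Let $(\psi_j)$ be a $W$-family, and let $a$ and $Z$ be as in Proposition \ref{p:ave}. The trace bound of Proposition \ref{p:husimi}(iii) gives $\sum_jm_{\psi_j}(Z)\leq C\lambda^dL(Z)$. By Propositions \ref{p:ave} and \ref{p:LD},
\begin{equation}\label{e:one}
\sharp\{j:\ |\mu_{\psi_j}(a)-\bar a|>C_0\eps\bar a\}\leq\frac{C\lambda^dL(Z)}{\eps\bar a^2}\leq C\lambda^dr^{-2d}\exp\Big(-c\,\frac{r^{d-1}\log\lambda}{|\log r|}\Big).
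\end{equation}

It remains to treat all centres at once. We may assume $\eps<\frac14$. Choose smooth functions $f^\pm:[0,\infty)\to[0,1]$ such that
\begin{itemize}
\item $f^-=1$ on $[0,1-2\eps]$, and $f^-=0$ on $[1-\eps,\infty)$;
\item $f^+=1$ on $[0,1+\eps]$, and $f^+=0$ on $[1+2\eps,\infty)$.
\end{itemize}
Take an $\eps r$-dense subset of $M$ with $O_\eps(r^{-d})$ points. For each of its points $y$, put
$$a_y^\pm=r^{-1}f^\pm\big(\dist(y,\cdot)/r\big).$$
These are $A$-bumps of radius $r$, with $A=A(\eps)$. If $\dist(x,y)<\eps r$ and $r\leq r_0(\eps)$, then
$$r\,a_y^-\leq\mathbf 1_{B(x,r)}\leq r\,a_y^+,\qquad r\,\bar a_y^\pm=(1+O(\eps))\vol B(x,r).$$
Discard the indices counted in \eqref{e:one}, for each of the functions $a_y^\pm$. Every remaining index satisfies $D(\psi_j,r)\leq C_1\eps$, with $C_1$ depending only on $M$. Replacing $\eps$ by $\eps/C_1$ proves Theorem \ref{t:main}.

\section{On Question 2}

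Theorem \ref{t:sharp} follows from a count of dimensions. A spectral window of width $1/\log\lambda$ typically contains about $\lambda^{d-1}/\log\lambda$ states, while their restrictions to a ball of radius $r$ have only about $(r\lambda)^{d-1}$ degrees of freedom. We shall use the standard bounds, uniform in $y\in M$ and $s\geq 0$,
\begin{equation}\label{e:hor}
\sum_{|\lambda_j-s|\leq1}|\phi_j(y)|^2\leq C(1+s)^{d-1},\qquad\sum_{\lambda_j\leq2\lambda}\big(|\phi_j(y)|^2+\lambda^{-2}|\nabla\phi_j(y)|^2\big)\leq C\lambda^d.
\end{equation}
The first is H\"ormander's \cite{Hor}. The second follows from the usual estimates for the heat kernel on the diagonal.

Choose $R=R(\lambda)\to\infty$ with $R\leq\lambda^{1/2}$ and $R\,r^{d-1}\log\lambda\to0$. Let $B'=B(x,2r)$. Let $\chi:M\to[0,1]$ be equal to $1$ on $B(x,r)$ and supported in $B'$, with $|\nabla^l\chi|\leq Cr^{-l}$ for $l=1,2$. Cut $[\lambda,2\lambda)$ into $O(\lambda\log\lambda)$ intervals $I$ of length at most $W/\log\lambda$, and let $\cH_I$ be the corresponding spectral subspaces of $P$.

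Fix $I$, with left endpoint $s$. Let $\Pi$ be the spectral projector of $P$ on $[s-R/r,s+R/r]$, and put $Q=\mathbf 1_{B'}\Pi\mathbf 1_{B'}$. Since $1\leq R/r\leq\lambda$, \eqref{e:hor} gives $\Tr Q\leq CR(r\lambda)^{d-1}$. So the span $E$ of the eigenvectors of $Q$ with eigenvalue larger than $\frac12$ has dimension at most $CR(r\lambda)^{d-1}$. Put
$$\cH_I'=\{\psi\in\cH_I:\ \chi\psi\perp E\}.$$
The sum over $I$ of the codimensions of $\cH_I'$ in $\cH_I$ is $O(R\,r^{d-1}\lambda^d\log\lambda)=o(\lambda^d)$.

For $\psi\in\cH_I'$ we have $\|\Pi\chi\psi\|^2=\la Q\chi\psi,\chi\psi\ra\leq\frac12\|\chi\psi\|^2$. Therefore
\begin{equation}\label{e:small}
\|\chi\psi\|^2\leq2\|(1-\Pi)\chi\psi\|^2\leq\frac{2r^2}{R^2\lambda^2}\,\|(\Delta+s^2)(\chi\psi)\|^2.
\end{equation}
Choose an orthonormal basis of each $\cH_I'$, and complete it to one of $\cH_I$. The union of these bases is a $W$-family.

Sum \eqref{e:small} over the basis of $\cH_I'$. The sum of the norms on the right is at most the squared Hilbert--Schmidt norm of $(\Delta+s^2)\chi$ on $\cH_I$, which we compute with the eigenfunctions. For $\lambda_j\in I$,
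$$|(\Delta+s^2)(\chi\phi_j)|\leq C\,\mathbf 1_{B'}\big((\lambda+r^{-2})|\phi_j|+r^{-1}|\nabla\phi_j|\big).$$
Summing also over $I$ and using \eqref{e:hor}, we find that the total of the masses $\mu_\psi(B(x,r))$, over the bases of all the $\cH_I'$, is at most $CR^{-2}r^d\lambda^d$. Hence all but $O(\lambda^d/R)$ of these vectors satisfy $\mu_\psi(B(x,r))\leq r^d/R$. This proves Theorem \ref{t:sharp}.

\section{The congruence case}

Let $M=\Gamma\backslash X$ be a compact congruence manifold. The plan is again to replace the observable by an average with the same diagonal matrix elements, and to bound a trace. The number of samples is now so large that a second moment is enough. In this section $N$ denotes an exponent that depends only on $\bG$ and $\IF$, and may increase from line to line.

\subsection{Hecke operators}
Put $\cB=\bG(\IA_f)/K_f$, with base point $o$. By strong approximation, $\bG(\IF)$ acts transitively on $\cB$, and the stabilizer of $o$ is $\Gamma$. Thus
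$$M=\bG(\IF)\backslash(X\times\cB),\qquad TM=\bG(\IF)\backslash(TX\times\cB).$$
We write $[x,b]$ and $[x,\xi,b]$ for the classes. For each $b$, the map $x\mapsto[x,b]$ is a Riemannian covering. Fix a relatively compact fundamental domain $\cF\subset X$ for $\Gamma$.

A compactly supported bi-$K_f$-invariant function $\tau$ defines a kernel $\tau(gK_f,g'K_f)=\tau(g^{-1}g')$ on $\cB$. It acts on functions on $M$ by
$$(\tau f)([x,b])=\sum_{b'}\tau(b,b')f([x,b']),$$
and in the same way on functions on $TM$. The adjoint has the transposed kernel when $\tau$ is real.

Call a finite place $v$ \emph{good} if $\bG$ splits over $\IF_v$, if $K_f$ has a hyperspecial direct factor $K_v$, and if the $\phi_j$ are eigenfunctions of the Hecke algebra at $v$. We are free to discard finitely many places. Let $q_v$ be the cardinality of the residue field, and let $\cV$ be the set of good places with $Q\leq q_v\leq2Q$. By Chebotarev's theorem,
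$$cQ/\log Q\leq|\cV|\leq CQ\qquad\text{for large }Q.$$

The root datum is the same at all good places. For a dominant cocharacter $\beta$, let $n_{v,\beta}$ be the number of cosets of $K_v$ in $K_v\beta(\varpi_v)K_v$. Let $\tau_{v,\beta}$ be $n_{v,\beta}^{-1/2}$ times the indicator function of this double coset. These functions are orthonormal in $\ell^2(\bG(\IF_v)/K_v)$, and $\tau_{v,0}$ is the identity. We use two known facts, with constants that depend on $\beta$ but not on $v$.

\smallskip
{\bf (H1)} \emph{We have $n_{v,\beta}\asymp q_v^{2\la\rho,\beta\ra}$, where $\rho$ is half the sum of the positive roots. The operator norm of $\tau_{v,\beta}$ on $\ell^2(\bG(\IF_v)/K_v)$ is $O(1)$.}

\smallskip
This follows from Macdonald's formula \cite{Mac}; see also \cite{Gr}. The Satake transform of $q_v^{-\la\rho,\beta\ra}\mathbf 1_{K_v\beta(\varpi_v)K_v}$ is a trigonometric polynomial whose coefficients are fixed polynomials in $1/q_v$. The operator norm is its supremum on the compact dual torus.

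\smallskip
{\bf (H2)} \emph{There is $\theta>0$ such that, for $\beta\neq0$, the averaging operator $n_{v,\beta}^{-1/2}\tau_{v,\beta}$ has norm $O(q_v^{-\theta})$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash G_\infty)$.}

\smallskip
See \cite{COU}, and \cite{GMO} for number fields. When the absolute rank is at least two, this is Oh's uniform bound for matrix coefficients \cite{Oh}. In type $A_1$ it follows from the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound.

\smallskip
The next lemma is the Iwaniec--Sarnak device for producing large Hecke eigenvalues \cite{IS}; see \cite{SV} for general groups.

\begin{lem}\label{l:ampl} There are $c>0$ and a finite set $S$ of nonzero dominant cocharacters such that, for every good $v$ and every $j$,
$$\sum_{\beta\in S}\|\tau_{v,\beta}\phi_j\|^2\geq c.$$
\end{lem}

\begin{proof}
Fix $\beta_0\neq0$, and put $\tau=\tau_{v,\beta_0}$. Then $\tau^*\tau=1+\sum c_\beta\tau_{v,\beta}$, where $\beta$ runs over a finite set of nonzero cocharacters independent of $v$. By (H1), $\tau^*\tau$ is bounded in $\ell^2$, so the $c_\beta$ are bounded. Applying the identity to $\phi_j$ gives
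$$1\leq\|\tau\phi_j\|^2+\sum|c_\beta|\,\|\tau_{v,\beta}\phi_j\|.$$
Take for $S$ these cocharacters, together with $\beta_0$.
\end{proof}

Let $\cS\subset\cB$ be the union of the supports of the functions $(\tau_{v,\beta}^*\tau_{v,\beta})(o,\cdot)$, for $v\in\cV$ and $\beta\in S$. By (H1), $|\cS|=O(Q^N)$.

\subsection{Separation of the Hecke neighbours}
The following lemma plays the part of the Ehrenfest time. It says that the points $[x,b]$, $b\in\cS$, are usually more than a wavelength apart, as long as $Q$ is a small power of $1/h$.

\begin{lem}\label{l:sep} For $0<h\leq\frac12$, the set of $x\in\cF$ such that $\dist([x,b],[x,b'])\leq2h$ for some $b\neq b'$ in $\cS$ has measure $O(Q^Nh)$.
\end{lem}

\begin{proof}
It is enough to treat one pair $b\neq b'$. The condition means that $\dist(x,\gamma x)\leq2h$ for some $\gamma\in\bG(\IF)$ with $\gamma b'=b$.

\emph{The elements $\gamma$.} Such a $\gamma$ lies in a fixed compact subset of $G_\infty$. Write $b=gK_f$ and $b'=g'K_f$. Then $\gamma\in gK_fg'^{-1}$. Hence the entries of $\gamma$ in a fixed faithful representation, and those of $\Ad\gamma$ in a fixed $\IF$-basis, have a common integer denominator of size $O(Q^N)$ that depends only on $b$ and $b'$. So there are $O(Q^N)$ possibilities for $\gamma$.

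None of them is central. Indeed, a central element lies in $K_v$ at every good place, while $b$ and $b'$ have different components at some good place. Thus $\Ad\gamma-1$ has a nonzero entry. All the conjugates of this entry are bounded, and the norm of a nonzero algebraic integer is at least $1$ in modulus. So the entry has modulus at least $cQ^{-N}$ at each archimedean place. At a place where $\bG$ is not compact, the adjoint group acts faithfully on the corresponding factor of $X$. It follows that
$$\Delta(\gamma):=\sup_{x\in\cF}\dist(x,\gamma x)\geq cQ^{-N}.$$

\emph{The points moved little by one $\gamma$.} We claim that $E=\{x\in\cF:\dist(x,\gamma x)\leq2h\}$ has measure $O(h/\Delta(\gamma))$. This will finish the proof. Pick $x_0\in E$. Write $\gamma=tu$ as isometries, where $t$ is the transvection from $x_0$ to $\gamma x_0$ and $u$ fixes $x_0$. The isometry $t$ moves the points of any fixed bounded set by $O(h)$. In exponential coordinates at $x_0$, which are bi-Lipschitz on bounded sets, $u$ is an orthogonal matrix $U$. Therefore $E$ is contained in
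$$\{\xi:\ |\xi|\leq C,\ |(U-1)\xi|\leq Ch\},$$
a set of measure $O(h/\|U-1\|)$. Also $\Delta(\gamma)\leq C(h+\|U-1\|)$. Either $\|U-1\|\geq\Delta(\gamma)/2C$, and the claim follows, or $h\geq\Delta(\gamma)/2C$, and it is trivial.
\end{proof}

\subsection{Averaging over the correspondences}
Let $\kappa\in L^\infty(TM)$ be supported in $\{|\xi|\leq1\}$. Define
$$I_h(\kappa)f(y)=\int_{T_yM}\kappa(y,\xi)\,f(\exp_yh\xi)\,d\xi.$$
This is a semiclassical quantization of the fibrewise Fourier transform of $\kappa$. We call $\kappa$ \emph{balanced} if it is orthogonal to the functions in $L^2(TM)$ whose lift to $TX$ is $G_\infty$-invariant.

Let $\mathfrak p$ be the tangent space of $X$ at the origin. Then $L^2(TM)$ is the space of $K_\infty$-invariant vectors in $L^2(\Gamma\backslash G_\infty)\otimes L^2(\mathfrak p)$, and the Hecke operators act on the first factor. Balanced functions are those whose first component is orthogonal to the constants. So the bound (H2) applies to them.

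\begin{prop}\label{p:hecke} There is $\delta\in(0,1)$ such that, for $h$ small and $\kappa$ balanced,
$$\sum_j|\la I_h(\kappa)\phi_j,\phi_j\ra|^2\leq Ch^{-d+\delta}\|\kappa\|_\infty^2.$$
\end{prop}

\begin{proof}
Assume $\|\kappa\|_\infty=1$, and put
$$\mathcal A=\sum_{v\in\cV}\sum_{\beta\in S}\tau_{v,\beta}^*\,I_h(\kappa)\,\tau_{v,\beta}.$$
Since $\phi_j$ is a Hecke eigenfunction,
$$\la\mathcal A\phi_j,\phi_j\ra=\la I_h(\kappa)\phi_j,\phi_j\ra\sum_{v,\beta}\|\tau_{v,\beta}\phi_j\|^2.$$
By Lemma \ref{l:ampl},
\begin{equation}\label{e:HS}
\sum_j|\la I_h(\kappa)\phi_j,\phi_j\ra|^2\leq C|\cV|^{-2}\,\Tr(\mathcal A^*\mathcal A).
\end{equation}

\emph{The averaged symbol.} Unwinding the definitions, we find
\begin{equation}\label{e:A}
(\mathcal Af)([x,o])=\sum_{b\in\cS}\int_{|\xi|\leq1}k(x,\xi,b)\,f([\exp_xh\xi,b])\,d\xi,
\end{equation}
where $k=\sum_{v\in\cV}k_v$ and
$$k_v(x,\xi,b)=\sum_{\beta\in S}\sum_{b'}\tau_{v,\beta}(b',o)\,\kappa([x,\xi,b'])\,\tau_{v,\beta}(b',b).$$
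The kernels $\tau_{v,\beta}$ are nonnegative, so $|k_v(x,\xi,b)|\leq\sum_\beta(\tau_{v,\beta}^*\tau_{v,\beta})(o,b)$. By (H1),
$$\sum_b|k_v(x,\xi,b)|^2\leq C.$$
As a function of $b$, $k_v$ is supported in $\bG(\IF_v)\cdot o$. For different places, these sets meet only at $o$. At that point,
$$k_v(x,\xi,o)=\sum_{\beta\in S}\big(n_{v,\beta}^{-1/2}\tau_{v,\beta}^*\kappa\big)([x,\xi,o]).$$
By (H2), this function has norm $O(Q^{-\theta})$ in $L^2(TM)$. Treating $b\neq o$ and $b=o$ separately, we obtain
\begin{equation}\label{e:symbol}
\int_\cF\int_{|\xi|\leq1}\sum_b|k(x,\xi,b)|^2\,d\xi\,dx\leq C|\cV|+C|\cV|^2Q^{-2\theta}.
\end{equation}

\emph{The trace.} Let $h$ be smaller than the injectivity radius of $M$. For fixed $x$, the term of index $b$ in \eqref{e:A} is the scalar product of $f$ with a function $e_{x,b}$ on $M$. This function is supported in the ball of radius $h$ about $[x,b]$, and
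$$\|e_{x,b}\|^2\leq Ch^{-d}\int|k(x,\xi,b)|^2d\xi.$$
We have
$$\Tr(\mathcal A^*\mathcal A)=\int_\cF\Big\|\sum_{b\in\cS}e_{x,b}\Big\|^2dx.$$
Outside the set of Lemma \ref{l:sep}, the $e_{x,b}$ have disjoint supports, and we use \eqref{e:symbol}. On that set, the integrand is $O(Q^Nh^{-d})$ by the triangle inequality. Hence
$$\Tr(\mathcal A^*\mathcal A)\leq Ch^{-d}\big(|\cV|+|\cV|^2Q^{-2\theta}+Q^Nh\big).$$
Take $Q=h^{-1/N}$. The right-hand side of \eqref{e:HS} is then at most $Ch^{-d}(Q^{-1}\log Q+Q^{-2\theta})$.
\end{proof}

\subsection{Proof of Theorem \ref{t:arith}}
We may assume that $\lambda$ is large.

For (i), we may also assume $\int a\,dx=0$. Let $\chi\geq0$ be a bounded radial function on $\IR^d$, of integral one, supported in the unit ball. The function $\kappa(y,\xi)=a(y)\chi(\xi)$ is balanced, and $I_h(\kappa)=a\,I_h(\chi)$. The operator $I_h(\chi)$ is an invariant integral operator, so $I_h(\chi)\phi_j=t_j\phi_j$ for some scalar $t_j$. Since the geodesic flow preserves the Liouville measure,
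$$|1-t_j|=\|\phi_j-I_h(\chi)\phi_j\|\leq h\|\nabla\phi_j\|=h\lambda_j.$$
With $h=1/(2\lambda)$ we get $|t_j|\geq\frac12$ for $\lambda_j\leq\lambda$. Proposition \ref{p:hecke} now gives (i).

For (ii), we may assume $\int\sigma_A\,dL=0$. By dyadic summation it is enough to sum over $\lambda_j\in[\lambda,2\lambda]$. Put $h=1/\lambda$, and take $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. Let $\kappa$ be the fibrewise inverse Fourier transform of $\chi(|\eta|)\sigma_A(y,\eta)$, normalized so that
$$\int\kappa(y,\xi)e^{i\eta\cdot\xi}d\xi=\chi(|\eta|)\sigma_A(y,\eta).$$
It is rapidly decreasing in $\xi$. In rank one, the invariant functions on $TX$ are the functions of $|\xi|$, and the Fourier transform preserves this class. So $\kappa$ is orthogonal to them. Put $R=h^{-\delta/(4d)}$, with $\delta$ as in Proposition \ref{p:hecke}. Then
$$\kappa'(y,\xi)=R^d\,\kappa(y,R\xi)\,\mathbf 1_{|\xi|\leq1}$$
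is balanced, and $\|\kappa'\|_\infty=O(R^d)$.

Up to $O(h^\infty)$ in operator norm, $I_{Rh}(\kappa')$ is the quantization of $\chi(|\eta|)\sigma_A$ defined by the exponential map. Two quantizations with the same principal symbol differ by $O(h)$, so
$$\|I_{Rh}(\kappa')-A\chi(hP)\|=O(h).$$
By Proposition \ref{p:hecke}, the sum in question is at most
$$C(Rh)^{-d+\delta}R^{2d}+Ch^{-d+2}\leq Ch^{-d+\delta/2}.$$
This proves (ii), after renaming $\delta$.

\subsection{Proof of Corollary \ref{c:arith}}
Put $\delta'=\delta/(6d+5)$, $r=\lambda^{-\delta'}$ and $\varrho=r^2$. Partition $M$ into the Voronoi cells of a maximal $\varrho$-separated set. There are $O(\varrho^{-d})$ cells $E$. Each has diameter at most $2\varrho$ and volume of order $\varrho^d$. By Theorem \ref{t:arith}(i), applied to their indicator functions, all but
$$O(\lambda^{d-\delta}\varrho^{-3d-2})=O(\lambda^{d-\delta'})$$
of the indices with $\lambda_j\leq\lambda$ satisfy $|\mu_{\phi_j}(E)-\vol E|\leq\varrho^{d+1}$ for every cell. A ball of radius $r$ lies between two unions of cells whose volumes differ from its own by a factor $1+O(\varrho/r)$. So these indices satisfy $D(\phi_j,r)=O(r)$.

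For the sup norm, we follow the passage from small balls to pointwise bounds in \cite{HR}, with the spherical transform in place of the wave group. Let $\mathfrak a$ be a maximal flat subspace of $\mathfrak p$. Let $s_0+is_1\in\mathfrak a^*\otimes\mathbb C$ be the spectral parameter of $\phi_j$, so that $|s_0|=O(\lambda)$ and $|s_1|=O(1)$. Let $f$ be the Fourier transform of a smooth function supported in the unit ball of $\mathfrak a$, with $f\geq0$ on $\mathfrak a^*$ and $f(0)=1$. Put
$$H(s)=\sum_wf\big(r(ws-s_0)\big),$$
where $w$ runs over the Weyl group. Then $H(s_0)\geq1$, and $H(s_0+is_1)=H(s_0)+O(r)$.

By the Paley--Wiener theorem \cite[Chapter IV]{Hel}, $H$ is the spherical transform of an invariant kernel $K$ supported within distance $r$ of the diagonal. The Plancherel density is $O((1+|s|)^{d-\rk X})$, so
$$\|K(x,\cdot)\|_{L^2}^2\leq Cr^{-\rk X}\lambda^{d-\rk X}.$$
The operator with kernel $K$ multiplies $\phi_j$ by $H(s_0+is_1)$. By the Cauchy--Schwarz inequality,
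$$|\phi_j(x)|^2\leq Cr^{-\rk X}\lambda^{d-\rk X}\,\mu_{\phi_j}(B(x,r))\leq C(r\lambda)^{d-\rk X}.$$
This is the second assertion.

\section{Positive quantization}\label{s:quant}

We collect here the facts used in Sections \ref{s:ave} and \ref{s:count}. They are standard consequences of the semiclassical calculus \cite{Zw}. Positive quantizations are used in the same way in \cite{CdV,An,AR}.

\begin{prop}\label{p:husimi} There are $k\geq1$ and $C>0$ with the following property. For each $h=1/\lambda\leq1$, one can attach to every unit vector $\psi\in L^2(M)$ a positive measure $m_\psi$ on $S^*M$, so that (i)--(iii) hold. In (i) and (ii) we assume that $\|(P-s)\psi\|\leq w\leq1$ for some $s\in[\lambda,2\lambda]$.

(i) For $a\in C^\infty(M)$, $\ |m_\psi(a)-\mu_\psi(a)|\leq Ch^{1/2}\|a\|_{C^k}$.

(ii) For real $b\in C^\infty(S^*M)$, $\ |m_\psi(\dot b)|\leq2w\,m_\psi(b^2)^{1/2}+Ch^{1/2}\|b\|_{C^k}$.

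(iii) For every orthonormal family $(\psi_j)$, $\ \sum_jm_{\psi_j}\leq C\lambda^dL$ as measures.
\end{prop}

\begin{proof}
Use the anti-Wick quantization in a finite atlas, and glue with cutoffs whose squares sum to one. This gives a semiclassical quantization $\Op_h^+$ that sends a nonnegative symbol $f\in C_c^\infty(T^*M)$ to a nonnegative operator of trace at most $Ch^{-d}\int f$. For symbols supported in a fixed compact set, the remainders in the symbolic calculus are controlled by finitely many derivatives.

Take $\chi\in C_c^\infty((\frac14,4);[0,1])$ equal to $1$ on $[\frac12,3]$. For $b\in C^\infty(S^*M)$, put
$$B(b)=\Op_h^+\big(\chi(|\xi|)\,b(x,\xi/|\xi|)\big),\qquad m_\psi(b)=\la B(b)\psi,\psi\ra.$$
This functional is positive, so it is a measure. The trace bound gives (iii).

We have $B(a)=a\chi(hP)+O(h\|a\|_{C^k})$ in operator norm. The spectral theorem gives $\|(1-\chi(hP))\psi\|\leq2hw$, and (i) follows.

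The function $\chi(|\xi|)$ is invariant under the flow, so $i[P,B(b)]=B(\dot b)+O(h\|b\|_{C^k})$. Since $B(b)$ is selfadjoint,
$$|\la[P,B(b)]\psi,\psi\ra|=|\la[P-s,B(b)]\psi,\psi\ra|\leq2w\|B(b)\psi\|.$$
Finally, $\chi^2\leq\chi$ and the product formula give $\|B(b)\psi\|^2\leq m_\psi(b^2)+Ch\|b\|_{C^k}^2$. This proves (ii).
\end{proof}

\end{document}
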